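\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hd}{\dim_\mathrm{H}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\begin{document}

\title{Maximal averages and projections along Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study averages over the dilates of a Gibbs measure $\mu$ for a $C^3$ iterated function system on the line. When the system is non-linear, we prove the analogue of Bourgain's circular maximal theorem, however small the dimension of $\mu$ is. We also prove that Marstrand's projection theorem holds for almost every direction with respect to any such $\mu$, non-linear or not, and with respect to any Ahlfors regular measure.
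\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a compactly supported probability measure on $\R$. The averages of a Borel function $g$ over the dilates of $\mu$, and the associated maximal function, are
$$A_tg(x)=\int g(x+ty)\,d\mu(y),\qquad \cM g(x)=\sup_{t>0}A_t|g|(x).$$
For spheres in $\R^d$ the corresponding operator is bounded on $L^p$ for $p>d/(d-1)$, by theorems of Stein \cite{Stein} for $d\ge3$ and Bourgain \cite{Bourgain} for $d=2$. The reason is curvature. Its first consequence is the decay of $\widehat\mu$, and decay with an exponent above $1/2$ already gives a maximal theorem \cite{RdF}. The circle misses this threshold, and the maximal theorem then reflects a deeper consequence of curvature, known as \textit{local smoothing} \cite{MSS,Wolff}. On the line, decay with an exponent above $1/2$ forces $\mu$ to have a density, so no Cantor measure reaches the threshold.

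The first Cantor measures with $\cM$ bounded on some $L^p$, $p<\infty$, were constructed by {\L}aba and Pramanik \cite{LP}, answering a question of Aversa and Preiss. They are random and have dimension above $2/3$. Shmerkin and Suomala \cite{ShS} obtained random examples of every dimension above $1/2$. {\L}aba \cite{Laba} constructed measures of arbitrarily small dimension for which the maximal estimate holds with a small loss of derivatives. To our knowledge, no example of dimension at most $1/2$ was known, and no explicit singular example of any dimension.

For dynamically defined measures, \textit{non-linearity} has emerged as the substitute for curvature. Polynomial Fourier decay was proved for continued fraction measures by Kaufman \cite{Kaufman} and Jordan and Sahlsten \cite{JS}, for Patterson--Sullivan measures by Bourgain and Dyatlov \cite{BD}, and for Gibbs measures of totally non-linear expanding maps by Sahlsten and Stevens \cite{SS}. See \cite{ARW,BS,BKS} for extensions and \cite{LS} for explicit exponents. Here we show that the analogy with curvature extends to local smoothing and to the maximal theorem.

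We need some notation to state this. Let $\cA$ be a finite alphabet and let $f_a:[0,1]\to[0,1]$, $a\in\cA$, be $C^3$ maps with non-vanishing derivatives. For a word $w=a_1\dots a_n$ write $f_w=f_{a_1}\circ\dots\circ f_{a_n}$. We always assume:
\begin{itemize}
\item[(1)] \textit{Uniform contraction}: $\|f_w'\|_\infty\le D\Lambda^{-|w|}$ for some $D>0$ and $\Lambda>1$.
\item[(2)] \textit{Non-triviality}: the maps $f_a$ have no common fixed point.
\end{itemize}
No separation condition is imposed. Let $\pi:\cA^\N\to[0,1]$ be the coding map and $K=\pi(\cA^\N)$ the attractor. By a \textit{Gibbs measure} we mean $\mu=\pi_*m$, where $m$ is the equilibrium state of a H\"older potential on $\cA^\N$.

Put $\kappa_w=f_w''/f_w'$. For a left-infinite sequence $\alpha=\dots a_2a_1$ the limit $\kappa_\alpha=\lim_n\kappa_{a_n\dots a_1}$ exists uniformly. Our main hypothesis is:
\begin{itemize}
\item[(3)] \textit{Non-linearity}: $\kappa_\alpha(x_0)\ne\kappa_{\alpha'}(x_0)$ for some $\alpha,\alpha'$ and some $x_0\in K$.
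\end{itemize}
Suppose that (3) fails, and that either $K=[0,1]$ or the maps are analytic. Then all the $\kappa_\alpha$ equal one function $\kappa$ on $[0,1]$, and a solution of $h''/h'=\kappa$ conjugates every $f_a$ to an affine map. So in both settings of \cite{SS}, total non-linearity implies (3).

\begin{thm}\label{thm:max}
Let $\mu$ be a Gibbs measure for a system satisfying \emph{(1)--(3)}. Then there is $p_0<\infty$ such that
$$\|\cM g\|_{L^p(\R)}\le C_p\|g\|_{L^p(\R)}\qquad\text{for all }p\ge p_0.$$
Consequently, if $g\in L^{p_0}_{\mathrm{loc}}(\R)$, then $A_tg(x)\to g(x)$ as $t\to0$ for Lebesgue almost every $x$.
\end{thm}

Theorem \ref{thm:max} applies, for example, to the Hausdorff measure on every analytic Cantor set generated by a full shift and not conjugate to a self-similar one. It is deduced from the following local smoothing estimate.

\begin{thm}\label{thm:ls}
Under the same assumptions there are $p<\infty$ and $c>0$ such that, whenever $R\ge1$ and $\widehat g$ is supported in $\{R/2\le|\xi|\le2R\}$,
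\begin{equation}\label{eq:ls}
\int_1^2\|A_tg\|_p^p\,dt\le CR^{-1-c}\|g\|_p^p .
\end{equation}
\end{thm}

\begin{cor}\label{cor:unions}
Under the same assumptions, with $p$ and $c$ as in Theorem \ref{thm:ls} and $c\le1$:
\begin{itemize}
\item[(1)] $|\widehat\mu(\xi)|=O(|\xi|^{-c/p})$;
\item[(2)] if $E\subset\R\times(\R\setminus\{0\})$ is Borel and $\Hd E>1-c$, then $\bigcup_{(x,t)\in E}(x+tK)$ has positive Lebesgue measure.
\end{itemize}
\end{cor}

Part (1) contains the main theorem of \cite{SS} for $C^3$ maps. Our proof uses neither the sum-product theorem nor spectral gaps for transfer operators.

If $\mu$ is Ahlfors $\delta$-regular, testing on short intervals shows that $\cM$ is unbounded on $L^p$ for $p<1/\delta$. We do not reach this exponent. For badly approximable numbers, however, we find the correct order of its distance to $1$.

\begin{thm}\label{thm:gauss}
Let $K_D$ be the set of numbers in $[0,1]$ with all partial quotients at most $D$, let $\delta=\Hd K_D$, and let $\mu$ be the normalised $\delta$-dimensional Hausdorff measure on $K_D$. If $\delta>0.995$, then $\cM$ is bounded on $L^p$ for $p\ge1+180(1-\delta)$.
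\end{thm}

Since $1-\Hd K_D\sim6/(\pi^2D)$ by Hensley's theorem \cite{Hensley}, the critical exponent for $K_D$ exceeds $1$ by an amount comparable to $1/D$.

Part of the proof does not use non-linearity, and it yields a projection theorem. Write $\Pi_y(x,t)=x+ty$.

\begin{thm}\label{thm:proj}
Let $\mu$ be a Gibbs measure for a system satisfying \emph{(1)} and \emph{(2)}, or a compactly supported Ahlfors regular measure of positive dimension on $\R$. Let $E\subset\R^2$ be any Borel set. Then for $\mu$-almost every $y$,
$$\Hd\Pi_yE=\min\{1,\Hd E\},$$
and $\Pi_yE$ has positive Lebesgue measure if $\Hd E>1$.
\end{thm}

So Marstrand's theorem \cite{Marstrand} survives when the directions are confined to the middle-third Cantor set, or to any non-trivial self-similar set. The dimension of $\mu$ alone cannot give this, because the exceptional set estimate of Ren and Wang \cite{RW} is sharp. The closest results we know restrict the projected object instead: Orponen \cite{Orponen} treats Ahlfors regular planar sets, Fiedler and Stull \cite{FS} find sets of directions of small dimension that work for all weakly regular sets, and \cite{ARW2} treats dynamically defined measures.

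For linear systems we obtain the following.

\begin{thm}\label{thm:linear}
\begin{itemize}
\item[(1)] For all $\lambda\in(0,1)$ outside a set of Hausdorff dimension zero, the conclusion of Theorem \ref{thm:max} holds for the law $\mu_\lambda$ of $\sum_{n\ge0}\pm\lambda^n$ with independent uniform signs.
\item[(2)] Let $K$ be an affine image of the middle-third Cantor set. Let $Y\subset\R$ be non-empty, and suppose that for every $x\in Y$ there is $t\ne0$ with $x+tK\subset Y$. Then $\Hd Y=1$.
\end{itemize}
\end{thm}

Part (2) answers a question of Keleti and Shmerkin. Hochman \cite{Hochman2} had proved that $\Hd Y$ exceeds $\Hd K$ by a positive constant. We leave two problems open.

\begin{question}
Is $\cM$ bounded for all $p>1/\delta$ when $\mu$ is the Hausdorff measure on a continued fraction Cantor set of dimension $\delta$? Is $\cM$ bounded for some $p<\infty$ when $\mu$ is the middle-third Cantor measure? In the second case \eqref{eq:ls} is false, since $\widehat\mu$ does not decay.
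\end{question}

\textbf{Strategy and organisation of the proof.} Section \ref{sec:trees} shows that $\mu$ and the random variable $\kappa_\alpha(x)$ are non-concentrated at all scales. In Section \ref{sec:flat} we deduce an extension estimate in $L^p$ for large $p$, with an arbitrarily small power loss. The underlying flattening phenomenon is known \cite{RS,Khalil}, also on the parabola \cite{AO}. We need it uniformly, so we include a short proof, which follows Hochman \cite{Hochman} in using the spreading of sums of independent variables.

In Section \ref{sec:dec} we turn this into a decoupling inequality by the cone iteration of Pramanik and Seeger \cite{PS}, which {\L}aba \cite{Laba} applied to her $\Lambda(p)$ Cantor sets. It gives \eqref{eq:ls} with $R^{-1+\eps}$ in place of $R^{-1-c}$. The essential step is Section \ref{sec:gain}. A small piece of $\mu$ is the image of a larger piece under an almost quadratic map, whose curvature $\kappa_\alpha$ ranges over a second Cantor set. Averaging over the curvature improves the decoupling at a positive proportion of the scales, by an exponent that does not deteriorate as $p\to\infty$. Sections \ref{sec:max} and \ref{sec:geom} complete the proofs. The passage from decoupling to projections is in the spirit of \cite{GGM}.

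\section{Trees and non-concentration}\label{sec:trees}

\subsection{Notation} Write $e(x)=e^{2\pi ix}$ and $\jp x=1+|x|$. The constants in $\lesssim$ and $\approx$ never depend on scales, words or functions. The \textit{spectrum} of a function is the support of its Fourier transform. We say that $g\in L^p(\R)$ has \textit{unit frequency} if its spectrum lies in $\{1/2\le|\xi|\le2\}$. If a bounded function $F$ on $\R^d$, $d\le2$, has spectrum in a ball of radius $O(1/r)$, then the reproducing formula and Jensen's inequality give
\begin{equation}\label{eq:lc}
|F(x)|^p\lesssim\int|F(x-x')|^p\,r^{-d}\jp{x'/r}^{-20}\,dx'.
\end{equation}

\subsection{Trees}

\begin{definition}
Let $C_0\ge1$ and $0<\gamma\le1$. A \textit{tree} is a real random variable $y$ on a probability space $(\Omega,m)$, together with finite partitions $\cP_r$, $0<r\le1$, which refine as $r$ decreases and satisfy $\cP_1=\{\Omega\}$. For each $P\in\cP_r$, with conditional measure $m_P$, we require
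\begin{equation}\label{eq:tree}
\operatorname{diam}y(P)\le C_0r,\qquad m_P(|y-\lambda|\le tr)\le C_0t^\gamma\quad(\lambda\in\R,\ t>0).
\end{equation}
\end{definition}

In particular $y$ has variance $\gtrsim r^2$ on $P$. Fix $y_P\in y(P)$. The \textit{blow-up} $y^P=(y-y_P)/r$ on $(P,m_P)$ is again a tree with the same constants, and $|y^P|\le C_0$. An affine image of a tree with slope $\approx1$ is a tree, after enlarging $C_0$.

An Ahlfors $\delta$-regular measure with $0<\delta<1$ is the law of a tree with $\gamma=\delta$. For $r<1$ let $\cP_r$ be the partition of the support by the components of its $r$-neighbourhood. These have measure $\gtrsim r^\delta$. A component of length $Ar$ contains $\gtrsim A$ disjoint balls of measure $\gtrsim r^\delta$, so $A\lesssim A^\delta$ and $A\lesssim1$.

\subsection{Gibbs measures} Let $r_w$ be the length of $f_w[0,1]$. The chain rule gives
\begin{equation}\label{eq:cocycle}
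\kappa_{uv}=(\kappa_u\circ f_v)f_v'+\kappa_v .
\end{equation}
Hence $\kappa_w$ and $\kappa_w'$ are uniformly bounded, $|f_w'|\approx r_w$, $|f_w'''|\lesssim r_w$ and $r_{uv}\approx r_ur_v$.

Let $m(w)$ be the measure of the cylinder $[w]$, and let $m_w$ be the law of the tail $\omega$ of a sequence $w\omega\in[w]$. For a suitably normalised H\"older potential $\phi$, the measure $m_w$ has density proportional to $\exp S_{|w|}\phi(w\omega)$ with respect to $m$ \cite{Bowen}. In particular $m(uv)\approx m(u)m(v)$. Since $m$ is invariant, there is a measure $m^-$ on left-infinite sequences which gives mass $m(w)$ to the sequences ending in $w$.

\begin{lemma}\label{lma:gibbs}
There are $C_0$ and $\gamma\in(0,1]$ with the following properties.
\begin{itemize}
\item[(i)] For every word $w$, the variable $\pi(w\omega)/r_w$ on $(\cA^\N,m_w)$ is a tree.
\item[(ii)] $|dm_b/dm_{ab}-1|\le C_0r_b^\gamma$ for all words $a,b$.
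\item[(iii)] If \emph{(3)} holds and $x\in[0,1]$, then the law $\nu$ of $\kappa_\alpha(x)/2$ under $m^-$ is supported in $[-C_0,C_0]$ and satisfies
\begin{equation}\label{eq:decay}
\nu(B(\lambda,tr))\le C_0t^\gamma\,\nu(B(\lambda,C_0r))\qquad(\lambda\in\R,\ 0<t,r\le1).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\cP_r$ consist of the cylinders $[v]$ with $v$ minimal such that $r_{wv}\le r\,r_w$. Then $r_{wv}\approx r\,r_w$, so it suffices to bound
$$q(t)=\sup_{w,\lambda}m_w(|\pi(w\omega)-\lambda|\le tr_w).$$
By (2) there are words $a,b$ of the same length $n$ with $f_a[0,1]\cap f_b[0,1]=\varnothing$. For small $t$, a ball of radius $tr_w$ misses one of $f_{wa}[0,1]$ and $f_{wb}[0,1]$. Conditioning on the next $n$ letters gives $q(t)\le(1-c)q(Ct)$ with fixed $c>0$ and $C>1$. Thus $q(t)\lesssim t^\gamma$ for some $\gamma>0$.

(ii) The density $dm_{ab}/dm_b$ is proportional to $\exp S_{|a|}\phi(ab\omega)$. The oscillation of this Birkhoff sum in $\omega$ is exponentially small in $|b|$, and $r_b\ge e^{-C|b|}$.

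(iii) Take $\alpha,\alpha',x_0$ as in (3), and a word $u$ which maps $[0,1]$ into a small neighbourhood of $x_0$. By \eqref{eq:cocycle}, $|\kappa_{\alpha u}-\kappa_{\alpha'u}|\gtrsim1$ on $[0,1]$. Let $a,b$ be long suffixes of $\alpha u,\alpha'u$ of equal length. By \eqref{eq:cocycle} again, for every word $v$, the values at $x$ of $\kappa_\beta$ and $\kappa_{\beta'}$ differ by $\gtrsim r_v$ whenever $\beta$ ends in $av$ and $\beta'$ ends in $bv$. The recursion in (i), now extending words to the left, gives
$$m^-\big(|\kappa_\beta(x)-\lambda|\le tr_v\ \big|\ \beta\text{ ends in }v\big)\lesssim t^\gamma .$$
Partition the sequences $\beta$ by their shortest suffix $v$ with $r_v\le r$. On each class $\kappa_\beta(x)$ varies by $O(r)$. Summing over the classes that meet $B(\lambda,tr)$ proves \eqref{eq:decay}.
\end{proof}

\section{Flattening and an extension estimate}\label{sec:flat}

Put $\Gamma_1(y)=y$ and $\Gamma_2(y)=(y,y^2)$.

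\begin{prop}\label{prop:ext}
For every $\eps>0$ there is $p=p(\eps,C_0,\gamma)\ge4$ such that the following holds. For every tree with $|y|\le C_0$, every $d\in\{1,2\}$ and every ball $B\subset\R^d$ of radius $M\ge1$,
\begin{equation}\label{eq:ext}
\int_B\Big|\int h\,e(x\cdot\Gamma_d(y))\,dm\Big|^p dx\lesssim M^\eps\int|h|^p\,dm\qquad(h\in L^p(m)).
\end{equation}
If $3(1-\gamma)<\eps$, then one can take $p=4$.
\end{prop}

\begin{lemma}\label{lma:clt}
Let $Z$ be a random vector in $\R^2$, with finite partitions $\mathcal Q_r$, $0<r\le1$, which refine as $r$ decreases and have $\mathcal Q_1$ trivial. Suppose that on each atom of $\mathcal Q_r$ the range of $Z$ has diameter at most $Cr$ and the covariance matrix of $Z$ is at least $C^{-1}r^2I$. Let $\eta>0$. If $k$ is large in terms of $C$ and $\eta$, then the sum $S$ of $k$ independent copies of $Z$ satisfies
$$\Prob(|S-\lambda|\le\rho)\lesssim_{k,C}\rho^{2-\eta}\qquad(\lambda\in\R^2,\ 0<\rho\le1).$$
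\end{lemma}

\begin{proof}
Let $\rho_n=k^{-n/2}$, and let $S_n$ be the conditional expectation of $S$ given the atoms of $\mathcal Q_{\rho_n}$ of all $k$ copies. Condition on these atoms. Then $X=(S_{n+1}-S_n)/\rho_n$ is a sum of $k$ independent centred vectors of norm at most $C$. Each has covariance at least $(C^{-1}-C^2/k)I\ge(2C)^{-1}I$. We claim that
\begin{equation}\label{eq:claim}
\E e^{-|X-a|}\le C_1k^{-1}e^{-|a|/\sqrt k}\qquad(a\in\R^2),
\end{equation}
with $C_1$ depending only on $C$.

Choose $\zeta$ with $|\zeta|=k^{-1/2}\le1/2$ and $\zeta\cdot a=|a|/\sqrt k$. Then
$$e^{-|X-a|}\le e^{-\zeta\cdot a}e^{\zeta\cdot X}e^{-|X-a|/2},\qquad \E e^{\zeta\cdot X}\le e^{C^2/2}.$$
Under the probability measure with density proportional to $e^{\zeta\cdot X}$, the summands remain independent and bounded, with covariance $\gtrsim I$. So the characteristic function of $X$ is at most $e^{-ck|\xi|^2}$ in a fixed neighbourhood of $0$. By Esseen's concentration inequality, $X$ then lies in any given unit ball with probability $O(1/k)$. This proves \eqref{eq:claim}.

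Let $U_n=\exp(-|S_n-\lambda|/\rho_{n-1})$. Taking $a=(\lambda-S_n)/\rho_n$ in \eqref{eq:claim} gives $\E U_{n+1}\le C_1k^{-1}\E U_n$. Since $|S-S_n|\le Ck\rho_n$,
$$\Prob(|S-\lambda|\le\rho_n)\lesssim_{k,C}\E U_n\le(C_1/k)^n=\rho_n^{2-2\log C_1/\log k}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ext}]
We can centre $B$ at $0$ by modulating $h$. The case $d=1$ follows from the case $d=2$ by \eqref{eq:lc} in the second variable, so let $d=2$. Assume $\eps<1$, and put $\eta=\eps/5$ and $\sigma=M^{-\eta}$. Let $\tau$ and $\tau_P$ be the laws of $\Gamma_2(y)$ under $m$ and $m_P$.

Call $P,P'\in\cP_\sigma$ \textit{far} if $|y_P-y_{P'}|\ge C_1\sigma$, where $C_1$ is a large constant. For such a pair write $a=y_P$, $b=y_{P'}$ and
$$\Psi(y)=\frac{((y-b)^2,(y-a)^2)}{2(a-b)} .$$
The derivative $\Psi'$ is within $O(C_0/C_1)$ of $(1,0)$ on the convex hull of $y(P)$, and of $(0,-1)$ on that of $y(P')$. Hence $Z=\sigma^{-1}(\Psi(y(\omega))+\Psi(y(\omega')))$, on $P\times P'$ with the partitions induced by $\cP_{\sigma r}\times\cP_{\sigma r}$, satisfies the hypotheses of Lemma \ref{lma:clt} with a constant depending only on $C_0,\gamma$.

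Now $\sigma^{-1}\Psi$ is the image of $\Gamma_2$ under an affine map with Lipschitz constant $O(\sigma^{-2})$. For large $k$, the measure $(\tau_P*\tau_{P'})^{*k}$ therefore gives mass $\lesssim(M\sigma^2)^{-2+\eta}\le M^{-2+\eps}$ to every ball of radius $1/M$. By Plancherel's theorem,
$$\int_{2B}|\widehat\tau_P\,\widehat\tau_{P'}|^{2k}\lesssim M^\eps .$$
By \eqref{eq:tree}, the pairs that are not far have total mass $O(\sigma^\gamma)$. Thus
$$|\widehat\tau|^2\lesssim\sigma^\gamma+\sum_{P,P'\text{ far}}m(P)m(P')|\widehat\tau_P\,\widehat\tau_{P'}|.$$
If also $k\ge1/(\gamma\eta)$, Jensen's inequality gives $\int_{2B}|\widehat\tau|^{4k}\lesssim M^\eps$.

Take $p=8k$, and let $T:L^2(m)\to L^p(B)$ be the operator in \eqref{eq:ext}. The kernel of $TT^*$ is $\widehat\tau(x'-x)$, so Young's inequality gives $\|T\|^p\le\int_{2B}|\widehat\tau|^{p/2}\lesssim M^\eps$. This implies \eqref{eq:ext}.

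For the last assertion we use the restriction theorem for the parabola \cite{Fefferman,Zygmund} in its local form: if $H$ is supported in the $O(1/M)$-neighbourhood of a fixed arc, then $\|\widehat H\|^4_{L^4(B)}\lesssim_\eta M^{-3+\eta}\|H\|_4^4$ for every $\eta>0$. Let $H$ be $\Gamma_2(y)_*(h\,dm)$ mollified at a scale $c/M$. The mollification of $\tau$ is $O(M^{2-\gamma})$, so H\"older's inequality gives $\|H\|_4^4\lesssim M^{6-3\gamma}\int|h|^4dm$. Hence \eqref{eq:ext} holds for $p=4$ with the factor $M^{3(1-\gamma)+\eta}$.
\end{proof}

\section{Decoupling}\label{sec:dec}

In this section and the next we fix $\eps>0$ and take $p$ from Proposition \ref{prop:ext}. All families indexed by $\omega\in\Omega$ are assumed measurable.

\begin{lemma}\label{lma:step}
Let $y$ be a tree with $|y|\le C_0$, let $d\in\{1,2\}$ and $M\ge1$. Let $F_\omega$ be uniformly bounded functions on $\R^d$ with spectrum within $O(1/M)$ of $\Gamma_d(y(\omega))$. For a weight $W\ge0$ put $W^*(x')=\sup_x\jp{(x-x')/M}^{-10}W(x)$. Then
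$$\int\Big|\int F_\omega\,dm\Big|^pW\,dx\lesssim M^{-d+\eps}\iint|F_\omega|^pW^*\,dx\,dm .$$
\end{lemma}

\begin{proof}
Let $H_\omega(x)=e(-x\cdot\Gamma_d(y(\omega)))F_\omega(x)$. Then $H_\omega=H_\omega*\varphi_M$, where $\varphi_M=M^{-d}\varphi(\cdot/M)$ and $\varphi$ is a fixed Schwartz function. Hence
$$\int F_\omega(x)\,dm=\int\varphi_M(x-x')E_{x'}(x)\,dx',\qquad E_{x'}(x)=\int H_\omega(x')e(x\cdot\Gamma_d(y))\,dm .$$
Apply Jensen's inequality in $x'$, and use
$$|\varphi_M(x-x')|W(x)\lesssim M^{-d}\jp{(x-x')/M}^{-10}W^*(x').$$
Covering $\R^d$ by balls of radius $M$, we see from \eqref{eq:ext} that
$$\int\jp{(x-x')/M}^{-10}|E_{x'}(x)|^p\,dx\lesssim M^\eps\int|F_\omega(x')|^p\,dm .$$
Integrating in $x'$ completes the proof.
\end{proof}

\begin{prop}\label{prop:dec}
Let $y$ be a tree and $L\ge1$. Suppose that $F_\omega\in L^p(\R^2)$ has spectrum in $\{(\xi,\eta):1/2\le|\xi|\le2,\ |\eta-\xi y(\omega)|\lesssim1/L\}$. Then
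$$\Big\|\int F_\omega\,dm\Big\|_p^p\lesssim L^{-1+2\eps}\int\|F_\omega\|_p^p\,dm .$$
\end{prop}

\begin{proof}
Fix an integer $n\ge p/\eps$ and put $M=L^{1/n}$. Split the range of $\xi$ into $O(M)$ intervals by a smooth partition of unity. At the cost of a factor $O(M^p)=O(L^\eps)$, we may assume that $|\xi-\xi_0|\le1/M$ on all the spectra, where $|\xi_0|\approx1$.

Write $F_P=\int F_\omega\,dm_P$. Let $P\in\cP_\sigma$ with $\sigma=M^{-j}$, $0\le j<n$. Replace the variables $(z,s)$ of $\R^2$ by $z'=z+sy_P$ and $s'=\xi_0\sigma s$. The frequency dual to $s'$ is $(\eta-\xi y_P)/(\xi_0\sigma)$. If $P'\in\cP_{\sigma/M}$ and $\omega\in P'\subset P$, then on the spectrum of $F_{P'}$ this frequency equals $y^P(\omega)+O(1/M)$. For each fixed $z'$ we can therefore apply Lemma \ref{lma:step} to the tree $y^P$, with $d=1$, $W=1$ and the function $F_{P'}$ attached to each $\omega\in P'$. Integrating in $z'$ gives
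$$\|F_P\|_p^p\lesssim M^{-1+\eps}\sum_{P'\subset P}m_P(P')\|F_{P'}\|_p^p .$$
Iterate this $n$ times and apply Jensen's inequality on the atoms of $\cP_{1/L}$.
\end{proof}

\begin{cor}\label{cor:strip}
Let $y$ be a tree, $L\ge1$, and $J$ an interval of length $O(L)$. Let $g_\omega$ have unit frequency, and let $Z$ be a real random variable with $|Z-y|\lesssim1/L$. Then
$$\int_J\int_\R\Big|\int g_\omega(z+sZ(\omega))\,dm\Big|^pdz\,ds\lesssim L^{2\eps}\int\|g_\omega\|_p^p\,dm .$$
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:dec} to $F_\omega(z,s)=\chi((s-s_0)/L)\,g_\omega(z+sZ(\omega))$. Here $s_0\in J$, and $\chi$ is a Schwartz function with compact spectrum and $|\chi|\ge1$ on a large interval around $0$.
\end{proof}

\section{Non-linearity and local smoothing}\label{sec:gain}

The next proposition turns the loss in Corollary \ref{cor:strip} into a gain by averaging over a curvature parameter. The notation $|s|\approx N^3$ means $C^{-1}N^3\le|s|\le CN^3$ for an arbitrary fixed $C$.

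\begin{prop}\label{prop:gain}
Let $y$ be a tree with $|y|\le C_0$, and let $\nu$ be a probability measure on $[-C_0,C_0]$ satisfying \eqref{eq:decay}. For $N\ge1$ and $g$ of unit frequency,
$$\int\int_{|s|\approx N^3}\int_\R\Big|\int g\big(z+s(y+N^{-2}\kappa y^2)\big)\,dm\Big|^pdz\,ds\,d\nu(\kappa)\lesssim N^{-\gamma/2+6\eps}\|g\|_p^p .$$
\end{prop}

\begin{proof}
Reflecting $g$ if necessary, we need only treat $s>0$. Fix an integer $n\ge p/\eps$ and put $M=N^{1/(2n)}$. At the cost of a factor $O(M^p)=O(N^{\eps/2})$, assume that the spectrum of $g$ is within $1/M$ of a point $\xi_0$. For an atom $P$ put
$$G_P(z,s,u)=\int g(z+sy+uy^2)\,dm_P .$$

\textbf{Step 1: weights.} Let $N^2\ell(s)$ be the point of $[C^{-1}N^3,CN^3]$ closest to $s$. Thus $\ell\approx N$, and $\ell$ is $N^{-2}$-Lipschitz. With $\psi_r(u)=r^{-1}\jp{u/r}^{-2}$, define for $1\le r\le N$
$$W_r(s,u)=\jp{s/N^3}^{-2}\int\psi_r(u-\ell(s)\kappa)\,d\nu(\kappa).$$
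By \eqref{eq:lc} in the variable $u$, the quantity to be estimated is $\lesssim\int|G_\Omega|^pW_1$. Here and below such integrals are over $\R^3$. We use three properties of the weights:
\begin{gather}
W_r(s+s',u+u')\lesssim\jp{s'/N}^4\jp{u'/r}^2W_r(s,u),\label{eq:W1}\\
\int W_r(s,u+u')\psi_{r'}(u')\,du'\lesssim W_{r'}(s,u)\qquad(r\le r'\le N),\label{eq:W2}\\
W_r\lesssim M^{1-\gamma}W_{Mr}\qquad(Mr\le N).\label{eq:W3}
\end{gather}
The first is immediate, and the second follows from $\psi_r*\psi_{r'}\lesssim\psi_{r'}$. For the third, let $\nu_s$ be the dilate of $\nu$ by $\ell(s)$. Since $Mr\lesssim\ell(s)$, \eqref{eq:decay} gives
$$r^{-1}\nu_s(B(v,r))\lesssim r^{-1}M^{-\gamma}\nu_s(B(v,O(Mr)))\lesssim M^{1-\gamma}(\nu_s*\psi_{Mr})(v).$$
Convolve with $\psi_r$. The left-hand side becomes comparable to $\nu_s*\psi_r$, and \eqref{eq:W3} follows.

\textbf{Step 2: one scale.} Let $P\in\cP_\sigma$, where $\sigma=M^{-j}$ and $0\le j<n$, and put $r=M^{2j}$. In the variables
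$$z'=z+sy_P+uy_P^2,\qquad s'=\xi_0\sigma(s+2uy_P),\qquad u'=\xi_0\sigma^2u$$
we have $z+sy+uy^2=z'+\xi_0^{-1}(s',u')\cdot\Gamma_2(y^P)$. So if $P'\in\cP_{\sigma/M}$ and $\omega\in P'\subset P$, then for fixed $z'$ the function $G_{P'}$ has spectrum within $O(1/M)$ of $\Gamma_2(y^P(\omega))$.

We apply Lemma \ref{lma:step} with $d=2$ and $W=W_r$, regarded as a function of $(s',u')$. A displacement of size $tM$ in $(s',u')$ changes both $s$ and $u$ by $O(tMr)$, and $Mr\le N$. Hence \eqref{eq:W3} and \eqref{eq:W1} give $W^*\lesssim M^{1-\gamma}W_{Mr}$. After integrating in $z'$ we obtain
\begin{equation}\label{eq:one}
\int|G_P|^pW_r\lesssim M^{-1-\gamma+\eps}\sum_{P'\subset P}m_P(P')\int|G_{P'}|^pW_{Mr}.
\end{equation}

\textbf{Step 3: smoothing the weight.} Put $r'=M^2r\le N$ and $b=y_{P'}$. Along the line $t\mapsto(z+tb^2,\,s-2tb,\,u+t)$, the expression $z+sy+uy^2$ changes by $t(y-b)^2$. On $P'$ we have $(y-b)^2\lesssim1/r'$. So the restriction of $G_{P'}$ to any such line has spectrum within $O(1/r')$ of $0$. By \eqref{eq:lc} and Fubini's theorem,
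$$\int|G_{P'}|^pW_{Mr}\lesssim\int|G_{P'}(z,s,u)|^p\int W_{Mr}(s+2tb,u-t)\,\frac{\jp{t/r'}^{-20}}{r'}\,dt\,dz\,ds\,du .$$
By \eqref{eq:W1} in the first variable and then \eqref{eq:W2}, the inner integral is $\lesssim W_{r'}(s,u)$. Thus \eqref{eq:one} holds with $W_{M^2r}$ in place of $W_{Mr}$.

\textbf{Step 4: conclusion.} Iterating $n$ times, and writing $\sigma=N^{-1/2}$, we get
$$\int|G_\Omega|^pW_1\lesssim N^{(-1-\gamma+\eps)/2}\sum_{P\in\cP_\sigma}m(P)\int|G_P|^pW_N .$$
Now $W_N(s,u)\lesssim\jp{s/N^3}^{-2}\psi_N(u)$. Fix $u$ and change variables to $(z+sy_P,\sigma s)$. Apply Corollary \ref{cor:strip} to the tree $y^P$, with $g_\omega=g(\cdot+uy(\omega)^2)$ and $L=\sigma N^3$. For every interval $J$ of length $N^3$ this gives
$$\int_J\int_\R|G_P|^p\,dz\,ds\lesssim\sigma^{-1}(\sigma N^3)^{2\eps}\|g\|_p^p=N^{1/2+5\eps}\|g\|_p^p .$$
Sum over $J$ and integrate in $u$. The total exponent of $N$ is
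$$\tfrac\eps2+\tfrac{-1-\gamma+\eps}2+\tfrac12+5\eps=-\tfrac\gamma2+6\eps.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ls}]
Take $\gamma$ from Lemma \ref{lma:gibbs}, put $\eps=\gamma/56$, and enlarge $C_0$ so that it serves for all the trees below. After rescaling, it suffices to prove that
\begin{equation}\label{eq:goal}
\int_R^{2R}\|A_sg\|_p^p\,ds\lesssim R^{-\gamma/28}\|g\|_p^p
\end{equation}
for $g$ of unit frequency and large $R$. Write $R=N^7$, $L=N^4$ and $\rho=N^{-2}$. Let $\cW$ be the set of minimal words $w$ with $r_w\le\rho$. The cylinders $[ab]$, $a,b\in\cW$, partition $\cA^\N$, and $r_{ab}\approx1/L$. Put
$$H_{ab}(z,s)=\int g(z+s\pi(ab\omega))\,dm_{ab}(\omega).$$

\textbf{Step 1: reduction to small cylinders.} Let $\chi$ be the indicator of $[3R/4,5R/2]$, convolved with an approximate identity whose spectrum lies in $[-1/L,1/L]$. Then $\chi$ is bounded, $|\chi|\ge1/2$ on $[R,2R]$, and the integral of $|\chi|^p$ outside $[R/2,3R]$ is $O(R^{-10})$. Apply Proposition \ref{prop:dec} to the tree $\pi$, with the function $\chi(s)H_{ab}(z,s)$ attached to each point of $[ab]$. The left-hand side of \eqref{eq:goal} is then
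\begin{equation}\label{eq:red}
\lesssim L^{-1+2\eps}\sum_{a,b\in\cW}m(ab)\int_{R/2}^{3R}\int_\R|H_{ab}|^p\,dz\,ds+R^{-10}\|g\|_p^p .
\end{equation}

\textbf{Step 2: quadratic approximation.} Fix $x_b\in f_b(K)$ and let $y=(\pi(b\omega)-x_b)/\rho$. This is a bounded tree on $(\cA^\N,m_b)$. Define $Z_1$ by
$$\pi(ab\omega)=f_a(x_b+\rho y)=f_a(x_b)+\rho f_a'(x_b)Z_1(\omega).$$
By Lemma \ref{lma:gibbs}(i), $Z_1$ is a tree on $(\cA^\N,m_{ab})$. Since $\rho|f_a'(x_b)|\approx1/L$, a change of variables bounds the double integral in \eqref{eq:red} by $O(LI_{ab})$, where
$$I_{ab}=\int_{|s|\approx N^3}\int_\R\Big|\int g(z+sZ_1)\,dm_{ab}\Big|^pdz\,ds .$$
Let $\alpha$ be any left-infinite sequence ending in $a$, and put $Z_0=y+\tfrac12\rho\kappa_\alpha(x_b)y^2$. By \eqref{eq:cocycle}, $\kappa_\alpha-\kappa_a=O(\rho)$. Taylor's theorem therefore gives $|Z_1-Z_0|\lesssim\rho^2=N^{-4}$. With $Z_t=(1-t)Z_0+tZ_1$,
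\begin{align*}
\int g(z+sZ_1)\,dm_{ab}={}&\int g(z+sZ_0)\,dm_b+\int\Big(1-\frac{dm_b}{dm_{ab}}\Big)g(z+sZ_0)\,dm_{ab}\\
&+s\int_0^1\int(Z_1-Z_0)\,g'(z+sZ_t)\,dm_{ab}\,dt .
\end{align*}
We estimate the last two terms by Corollary \ref{cor:strip} for the tree $Z_1$, at the scale $N^3$. By Lemma \ref{lma:gibbs}(ii), the first of them contributes $O(N^{-2\gamma p+6\eps})\|g\|_p^p$ to $I_{ab}$. Since $|s||Z_1-Z_0|\lesssim1/N$ and $\|g'\|_p\lesssim\|g\|_p$, the second contributes $O(N^{-p+6\eps})\|g\|_p^p$. Hence
\begin{equation}\label{eq:Iab}
I_{ab}\lesssim I_b(\kappa_\alpha(x_b)/2)+N^{-\gamma/2+6\eps}\|g\|_p^p,
\end{equation}
where
$$I_b(\kappa)=\int_{|s|\approx N^3}\int_\R\Big|\int g\big(z+s(y+N^{-2}\kappa y^2)\big)\,dm_b\Big|^pdz\,ds .$$

\textbf{Step 3: averaging over the curvature.} Integrate \eqref{eq:Iab} with respect to $m^-$ over the sequences $\alpha$ ending in $a$, and sum over $a\in\cW$. Each $\alpha$ has only $O(1)$ suffixes in $\cW$, because all words in $\cW$ have $r_a\approx\rho$. By Lemma \ref{lma:gibbs}(iii) and Proposition \ref{prop:gain},
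$$\sum_{a\in\cW}m(a)I_{ab}\lesssim\int I_b(\kappa_\alpha(x_b)/2)\,dm^-(\alpha)+N^{-\gamma/2+6\eps}\|g\|_p^p\lesssim N^{-\gamma/2+6\eps}\|g\|_p^p .$$
Since $m(ab)\approx m(a)m(b)$, the expression \eqref{eq:red} is
$$\lesssim L^{2\eps}N^{-\gamma/2+6\eps}\|g\|_p^p=N^{-\gamma/4}\|g\|_p^p .$$
This is \eqref{eq:goal}.
\end{proof}

\section{Proofs of the maximal theorems}\label{sec:max}

Let $\Delta_k$, $k\in\mathbb Z$, be smooth Littlewood--Paley projections to $\{2^{k-1}\le|\xi|\le2^{k+1}\}$, and let $\cM_{\mathrm{HL}}$ be the Hardy--Littlewood maximal operator.

\begin{proof}[Proof of Theorem \ref{thm:max}]
We use only \eqref{eq:ls}, with $p\ge2$ and $0<c\le1$, and argue as in \cite{MSS}. If $g$ has unit frequency, then $s\mapsto A_sg(z)$ has bounded spectrum. By \eqref{eq:lc} and the rescaled form of \eqref{eq:ls},
\begin{equation}\label{eq:sup}
\Big\|\sup_{R\le s\le2R}|A_sg|\Big\|_p^p\lesssim\int_{R/2}^{4R}\|A_sg\|_p^p\,ds+R^{-10}\|g\|_p^p\lesssim R^{-c}\|g\|_p^p\qquad(R\ge2).
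\end{equation}
Now let $g$ be a Schwartz function, and for $j\ge1$ put
$$\cM_jg=\sup_{k\in\mathbb Z}\ \sup_{2^{-k}\le t\le2^{1-k}}|A_t\Delta_{k+j}g| .$$
For $t\approx2^{-k}$, the frequencies of $g$ below $2^{k+1}$ contribute $O(\cM_{\mathrm{HL}}g)$ to $A_tg$. Hence $\sup_t|A_tg|\lesssim\cM_{\mathrm{HL}}g+\sum_{j\ge1}\cM_jg$. Rescaling \eqref{eq:sup} and using $p\ge2$, we get
\begin{equation}\label{eq:Mj}
\|\cM_jg\|_p^p\lesssim2^{-cj}\sum_k\|\Delta_{k+j}g\|_p^p\lesssim2^{-cj}\|g\|_p^p .
\end{equation}
Summing in $j$ proves the maximal inequality for non-negative test functions. It extends to non-negative lower semicontinuous functions by monotone convergence. It then extends to all Borel functions, since $|g|$ has lower semicontinuous majorants with norm arbitrarily close to $\|g\|_p$. Larger exponents follow by interpolation with $L^\infty$. Convergence almost everywhere follows from the density of continuous functions.
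\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
The maps $f_a(x)=1/(a+x)$, $1\le a\le D$, satisfy (1) and (2). The Gibbs measure with $m(w)\approx r_w^\delta$ is Ahlfors $\delta$-regular and comparable to Hausdorff measure, so we may work with it.

We check that Lemma \ref{lma:gibbs} holds with $\gamma=\delta$. Part (i) follows from Ahlfors regularity. Part (ii) holds because the normalised potential is a Lipschitz function of $\pi(\omega)$ on each cylinder $[a]$. For $\alpha=\dots a_2a_1$ we have $\kappa_\alpha(x)=-2/(x+[a_1;a_2,a_3,\dots])$. Reversing a word changes $r_w$ by a bounded factor, so the law of $\kappa_\alpha(x)$ is uniformly Ahlfors $\delta$-regular. This gives (iii).

Since $\delta>0.995$, we have $3(1-\gamma)<\gamma/56$. So we can take $p=4$ in Proposition \ref{prop:ext}, and \eqref{eq:goal} holds with $\gamma/28>1/30$. By \eqref{eq:Mj}, $\cM_j$ has norm $O(2^{-j/120})$ on $L^4$.

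On the other hand, for $t\approx2^{-k}$ the kernel of $A_t\Delta_{k+j}$ is $O(2^{j(1-\delta)}2^k\jp{2^kx}^{-2})$. Thus $\cM_jg\lesssim2^{j(1-\delta)}\cM_{\mathrm{HL}}g$, and $\cM_j$ has norm $O(2^{j(1-\delta)})$ on $L^q$ for every $q>1$. Interpolate, with weight $\vartheta=120(1-\delta)$ on $L^4$. The resulting norms are summable in $j$, since $\vartheta/120>(1-\vartheta)(1-\delta)$. Taking $q$ close to $1$, we find that $\cM$ is bounded whenever $1/p<1-90(1-\delta)$. This includes the stated range.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}(1)]
We split the measure as in \cite{Shmerkin}. Separating even and odd $n$ gives $\mu_\lambda=\mu_1*\mu_2$, where $\mu_1$ and $\mu_2$ are dilates of $\mu_{\lambda^2}$. Correspondingly $A_s=A_s^{(2)}A_s^{(1)}$. By the Erd\H{o}s--Kahane theorem (see \cite{Shmerkin}), outside a set of $\lambda$ of dimension zero there is $\beta>0$ with $|\widehat\mu_2(\xi)|\lesssim|\xi|^{-\beta}$.

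By Lemma \ref{lma:gibbs}(i), $\mu_1$ is the law of a tree. Corollary \ref{cor:strip} with $\eps=\beta/2$ gives $\int_R^{2R}\|A_s^{(1)}g\|_p^p\,ds\lesssim R^\beta\|g\|_p^p$ for $g$ of unit frequency. By interpolation between $L^2$ and $L^\infty$, the operator $A_s^{(2)}$ has $L^p$ norm $O(s^{-2\beta/p})$ on functions of unit frequency. So \eqref{eq:ls} holds with $c=\beta$, and the proof of Theorem \ref{thm:max} applies.
\end{proof}

\section{Proofs of the geometric results}\label{sec:geom}

Let $E\subset\R^2$ be Borel and $0<u<\Hd E$. By Frostman's lemma, $E$ carries a compactly supported probability measure $\theta$ with $\theta(B(v,r))\lesssim r^u$. Let $J$ be a compact interval such that $\theta$ is supported in $\R\times\operatorname{int}J$. If $F$ is bounded, with spectrum in a ball of radius $O(R)$, then \eqref{eq:lc} gives
\begin{equation}\label{eq:trace}
\int|F|^q\,d\theta\lesssim R^{2-u}\int_J\|F(\cdot,t)\|_q^q\,dt+R^{-10}\sup_t\|F(\cdot,t)\|_q^q .
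\end{equation}
When $E$ avoids the axis $t=0$, we may also arrange that $0\notin J$. We write $p'$ for the exponent dual to $p$.

\begin{lemma}\label{lma:dim}
Let $\tau$ be a probability measure on $\R$ with $\|\Delta_j\tau\|_{p'}\lesssim2^{jb/p}$ for all $j\ge0$. If $b<0$, then $\tau$ is absolutely continuous. If $b>0$, then $\tau$ vanishes on sets of Hausdorff dimension less than $1-b$.
\end{lemma}

\begin{proof}
For $b<0$ the Littlewood--Paley series converges in $L^{p'}$. For $b>0$, mollify $\tau$ at the scale $2^{-j}$ by a non-negative kernel with compact spectrum. The result has $L^{p'}$ norm $O(2^{jb/p})$. By H\"older's inequality, a union of $n$ intervals of length $2^{-j}$ has measure $\lesssim(n2^{-j(1-b)})^{1/p}$. For every $j_0$, a set of dimension less than $s<1-b$ can be covered using at most $2^{js}$ intervals of length $2^{-j}$ for each $j\ge j_0$. Sum over $j$ and let $j_0\to\infty$.
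\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
If $\mu$ is Ahlfors $1$-regular, then it is absolutely continuous and the statement is Marstrand's theorem. Otherwise $\mu$ is the law of a tree. Fix $\eps>0$ and the corresponding $p$, and let $R=2^j$. For functions $g_y$ with $\int\|g_y\|_p^p\,d\mu(y)\le1$, put
$$F(x,t)=\int(\Delta_jg_y)(x+ty)\,d\mu(y).$$
After rescaling, Corollary \ref{cor:strip} gives $\int_J\|F(\cdot,t)\|_p^p\,dt\lesssim R^{-1+2\eps}$. By \eqref{eq:trace}, $|\int F\,d\theta|\lesssim R^{(1-u+2\eps)/p}$. By duality,
$$\Big(\int\|\Delta_j(\Pi_y\theta)\|_{p'}^{p'}\,d\mu(y)\Big)^{1/p'}\lesssim2^{j(1-u+2\eps)/p}.$$
Hence, for $\mu$-almost every $y$, the measure $\Pi_y\theta$ satisfies the hypothesis of Lemma \ref{lma:dim} with $b=1-u+3\eps$. Let $u\to\Hd E$ and $\eps\to0$ along sequences with $b\ne0$. The upper bound on $\Hd\Pi_yE$ is trivial.
\end{proof}

In the two remaining proofs, $\tau$ is the image of $\theta\times\mu$ under $((x,t),y)\mapsto x+ty$. It is supported on $\bigcup_{(x,t)\in E}(x+tK)$, and $\int g\,d\tau=\int A_tg(x)\,d\theta(x,t)$.

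\begin{proof}[Proof of Corollary \ref{cor:unions}]
A Fourier multiplier is bounded pointwise by its $L^p$ operator norm, so (1) follows from \eqref{eq:sup}. For (2), choose $u>1-c$. By scaling and reflection, \eqref{eq:ls} holds with $J$ in place of $[1,2]$. Together with \eqref{eq:trace} it gives $\|\Delta_j\tau\|_{p'}\lesssim2^{j(1-u-c)/p}$. So $\tau$ is absolutely continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}(2)]
Let $\mu$ be the natural measure on $K$. Separating even and odd ternary digits gives $\mu=\mu_1*\mu_2$, where both factors are affine images of the Cantor--Lebesgue measure with ratio $1/9$. Write $A_t=A_t^{(2)}A_t^{(1)}$ accordingly. By a theorem of Christ \cite{Christ}, convolution with $\mu_2$ maps $L^2$ to $L^{2(1+c)}$ for some $c\in(0,1]$. By interpolation with $L^\infty$, it maps $L^p$ to $L^q$ with $q=(1+c)p$ for every $p\ge2$.

Let $Y'\supset Y$ be a $G_\delta$ set with $\Hd Y'=\Hd Y$. Then
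$$E=\{(x,t):t\ne0,\ x+tK\subset Y'\}$$
is a $G_\delta$ set whose first coordinate projection contains $Y$. Take $0<u<\Hd Y$ and $\theta,J,\tau$ as above. Fix $\eps>0$ and take $p$ as in Corollary \ref{cor:strip} for the tree $\mu_1$. If $g$ has spectrum in $\{R/2\le|\xi|\le2R\}$, then
$$\int_J\|A_tg\|_q^q\,dt\lesssim\|g\|_p^{q-p}\int_J\|A_t^{(1)}g\|_p^p\,dt\lesssim R^{-1+2\eps}\|g\|_p^q .$$
Bernstein's inequality gives $\sup_t\|A_tg\|_q^q\lesssim R^c\|g\|_p^q$. So \eqref{eq:trace} yields $\|\Delta_j\tau\|_{p'}\lesssim2^{j(1-u+2\eps)/q}$. Since $\tau(Y')=1$, Lemma \ref{lma:dim} shows that
$$1-\Hd Y\le\frac{1-u+2\eps}{1+c}.$$
Letting $\eps\to0$ and $u\to\Hd Y$ forces $\Hd Y=1$.
\end{proof}

\end{document}
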